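\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Embeddings of intrinsic Lipschitz graphs]{Bi-Lipschitz embeddings of intrinsic Lipschitz graphs in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first Heisenberg group $\He$ admits no bi-Lipschitz embedding into Hilbert space or into $L^1$. We determine which of these two obstructions survives on its intrinsic surfaces.

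We prove that every intrinsic Lipschitz graph in $\He$ embeds into $L^1$, with distortion depending only on the Lipschitz constant. In the other direction, we construct an $\He$-regular surface which does not embed, even locally, into any Euclidean space, into Hilbert space, or into $L^p$ for $1<p<4$. No such example has a H\"older continuous horizontal normal. For $p\geq4$, every intrinsic Lipschitz graph has big pieces which embed into $L^p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a metric space is whether it can be placed in a classical Banach space while changing distances by a bounded factor at most. By a theorem of P. Assouad \cite{A}, a doubling metric can be placed in a Euclidean space once it has been raised to a power smaller than one. The first Heisenberg group $\He$ is the standard example showing that the power is needed. S. Semmes \cite{S} deduced from P. Pansu's differentiation theorem that $\He$ embeds into no Euclidean space. The same is true for all uniformly convex targets \cite{CK1,LN2}, and, by a much harder theorem of J. Cheeger and B. Kleiner \cite{CK2}, for $L^1$. The rate at which embeddings into $L^1$ degenerate was found by A. Naor and R. Young \cite{NY}.

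It is natural to ask how much of the group these obstructions need. The embedding problem for surfaces in $\He$ was taken up by V. Chousionis, S. Li, V. Vellis and S. Zimmerman \cite{CLVZ}. They proved that planes embed into $\R^4$, and that surfaces of Euclidean class $C^{1,1}$ do so locally, away from characteristic points. They also found a compact porous subset of $\He$ which embeds into no Euclidean space.

The surfaces of geometric measure theory in $\He$ are far rougher than this. They are the \emph{$\He$-regular surfaces} and the \emph{intrinsic Lipschitz graphs} of B. Franchi, R. Serapioni and F. Serra Cassano \cite{FSS1,FSS2}, which take the place of $C^1$ surfaces and Lipschitz graphs. Their model is a vertical plane, which is bi-Lipschitz equivalent to $\R\times(\R,|\cdot|^{1/2})$ and hence embeds into $\R^3$. In Euclidean space, a Lipschitz graph is a bi-Lipschitz copy of its model, and there is nothing more to say. In $\He$ this fails already for $\He$-regular surfaces, as F. Bigolin and D. Vittone \cite{BV} showed. See \cite{DFO} for positive results on parametrisations when the normal is H\"older continuous, and \cite{MM} for recent unrectifiable examples.

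This leaves the following problem. \emph{Do $\He$-regular surfaces and intrinsic Lipschitz graphs embed, at least locally, into a Euclidean space? Do they embed into $L^1$?} As far as we know, neither question has been answered before. The purpose of this paper is to answer both, and the answers are different. Precise definitions are given in Section \ref{s:prelim}.

\begin{thm}\label{t:L1}
Every intrinsic $L$-Lipschitz graph in $\He$ admits a bi-Lipschitz embedding into $L^1$, with distortion depending only on $L$.
\end{thm}

This is special to the first Heisenberg group: in $\He^n$ with $n\geq2$, no entire intrinsic Lipschitz graph of codimension one embeds into $L^1$ (Remark \ref{r:higher}).

\begin{thm}\label{t:example}
There are an $\He$-regular surface $S\subset\He$ and a point $o\in S$ with the following property. If $\mathbb B$ is a Banach space with modulus of convexity of power type $p<4$, then no neighbourhood of $o$ in $S$ admits a bi-Lipschitz embedding into $\mathbb B$. There is also an intrinsic Lipschitz graph with this property.
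\end{thm}

The admissible spaces $\mathbb B$ include all Euclidean spaces, Hilbert space, and $L^p$ for $1<p<4$. For the remaining exponents we have a positive result, after removing a set of small measure.

\begin{thm}\label{t:pieces}
Let $\Gamma\subset\He$ be an entire intrinsic $L$-Lipschitz graph, let $B$ be a ball of radius $R$ centred on $\Gamma$, and let $0<\varepsilon<1$. There is a set $E\subset\Gamma\cap B$ with $\calH^3((\Gamma\cap B)\setminus E)\leq\varepsilon R^3$ which embeds into $L^p$, for every $4\leq p<\infty$, with distortion at most $C_L\varepsilon^{-1/4}$.
\end{thm}

The proof of Theorem \ref{t:pieces} also shows that the regularity in Theorem \ref{t:example} cannot be improved on the H\"older scale:

\begin{cor}\label{c:regular}
Every compact subset of an $\He$-regular surface embeds into $L^1$. If the surface has local defining functions with H\"older continuous horizontal gradient, then every compact subset also embeds into Hilbert space.
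\end{cor}

We do not know whether a whole intrinsic Lipschitz graph always embeds into $L^p$ for $4\leq p<\infty$. Nor do we know whether Theorem \ref{t:pieces} holds in Hilbert space: the obstruction in Theorem \ref{t:example} is carried by a set of $\calH^3$-measure zero.

Let us describe the ideas and their origins. The horizontal curves on an intrinsic graph correspond to the solutions of an ordinary differential equation whose right hand side is only H\"older continuous. They can therefore branch and merge. For Theorem \ref{t:example}, we make them do so at many scales, and obtain a version of the diamond spaces of T. Laakso \cite{La} and U. Lang and C. Plaut \cite{LP}. Such spaces were placed inside $\He$ by Li \cite{Li}, who found the exponent $4$. What we add is that they can be fitted inside a single regular surface. The passage from diamonds to non-embeddability by martingales is standard, see \cite{P,O}.

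For Theorem \ref{t:L1}, we start from Assouad's sum of bump functions over all scales. This sum fails to be Lipschitz along horizontal curves. We repair it by giving each bump a random sign, and a height proportional to the horizontal derivative of the preceding partial sum. The derivative then stays positive, so its $L^1$-norm equals its expectation, which never changes. Monotonicity along a distinguished family of curves is also behind the $L^1$-embeddings of diamond and Laakso spaces in \cite{GNRS,CK3}. Those constructions use a recursive graph structure, which a general intrinsic graph does not come with.

Theorem \ref{t:pieces} combines two known tools. One is the strong geometric lemma of Chousionis, Li and Young \cite{CLY}, for an integral version of the vertical $\beta$-numbers of Chousionis, K. F\"assler and T. Orponen \cite{CFO}. The other is the random decomposition of planar graphs from \cite{KPR,R}.

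Section \ref{s:prelim} contains the background. Theorems \ref{t:L1}, \ref{t:example} and \ref{t:pieces} are proved in Sections \ref{s:L1}, \ref{s:example} and \ref{s:pieces}, which can be read independently of each other. Corollary \ref{c:regular} is proved at the end.

\section{Preliminaries}\label{s:prelim}

We use the polarised model of $\He$, that is, $\R^3$ with the product
\[
(x,y,z)\cdot(x',y',z')=(x+x',\,y+y',\,z+z'+yx').
\]
The left invariant horizontal vector fields are $X=\partial_x+y\partial_z$ and $Y=\partial_y$. Let $d$ be the Carnot--Carath\'eodory distance for which they are orthonormal. It is left invariant, and homogeneous under the dilations $(x,y,z)\mapsto(rx,ry,r^2z)$. The projection to the $(x,y)$-plane is $1$-Lipschitz. For $q=(x,y,z)$ and $q'=(x',y',z')$,
\begin{equation}\label{e:dist}
d(q,q')\sim\max\big\{|x'-x|,\ |y'-y|,\ |z'-z-y(x'-x)|^{1/2}\big\}.
\end{equation}
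Balls are closed, and $\calH^3$ is the Hausdorff measure of $d$. We write $s\lesssim t$ for $s\leq Ct$, and $s\sim t$ for $s\lesssim t\lesssim s$. Whenever an intrinsic $L$-Lipschitz graph has been fixed, the constants may depend on $L$.

A map $f$ into a Banach space has \emph{distortion at most $D$} if, after multiplication by a constant, $d(q,q')\leq\|f(q)-f(q')\|\leq Dd(q,q')$ for all $q,q'$. All embeddings in this paper are bi-Lipschitz.

\begin{definition}[Intrinsic Lipschitz graphs]
Let $L\geq1$, and let $\phi$ be a real function on a subset of $\R^2$. For points $w=(x,z)$ and $w'=(x',z')$ of its domain, put
\[
\delta(w,w'):=\max\big\{|x'-x|,\ |z'-z-\phi(w)(x'-x)|^{1/2}\big\}.
\]
The function $\phi$ is \emph{intrinsic $L$-Lipschitz} if $|\phi(w')-\phi(w)|\leq L\delta(w,w')$ for all $w,w'$. Its graph $\Gamma=\{(x,\phi(x,z),z)\}$ is then an \emph{intrinsic $L$-Lipschitz graph}. It is \emph{entire} if $\phi$ is defined on $\R^2$.
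\end{definition}

This is the cone condition of \cite{FSS2}, written in coordinates for the vertical plane $\{y=0\}$. Graphs over other vertical planes are isometric images of these, and also count as intrinsic Lipschitz graphs.

\begin{definition}[$\He$-regular surfaces]
A continuous function $F$ on an open subset of $\He$ is of class $C^1_{\He}$ if $XF$ and $YF$ exist and are continuous. An \emph{$\He$-regular surface} is a set which is locally the zero set of such a function with $(XF,YF)\neq0$.
\end{definition}

We use the following facts from \cite{FSS1,FSS2,FSS3}.
\begin{itemize}
\item An intrinsic $L$-Lipschitz graph is contained in an entire intrinsic $L'$-Lipschitz graph, with $L'$ depending only on $L$.
\item Near each of its points, an $\He$-regular surface agrees with an entire intrinsic Lipschitz graph.
\item (Whitney extension.) Let $K\subset\He$ be compact, and let $g\colon K\to\R$ be continuous. Assume that, uniformly for $q,q'\in K$,
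\begin{equation}\label{e:whitney}
|y'-y-g(q)(x'-x)|=o(d(q,q'))\quad\text{as }d(q,q')\to0.
\end{equation}
Then there is $F\in C^1_{\He}(\He)$ with $F=0$ and $(XF,YF)=(-g,1)$ on $K$.
\end{itemize}

\subsection{Characteristics and bump functions}\label{ss:bumps}

Fix an entire intrinsic $L$-Lipschitz function $\phi$. We identify its graph with $\R^2$, and write $d(w,w')$ and $B(w,r)$ for the resulting distance and balls in $\R^2$. By \eqref{e:dist},
\[
d(w,w')\sim\delta(w,w').
\]
The parallelogram $\{w':\delta(w,w')\leq r\}$ has area $4r^3$. Hence $B(w,r)$ has area $\sim r^3$, the space $(\R^2,d)$ is doubling, and area is comparable to $\calH^3$.

A \emph{characteristic} is a solution of $\gamma'(x)=\phi(x,\gamma(x))$. Since $\phi$ is continuous and grows at most linearly, every point lies on a characteristic defined on all of $\R$. It need not be unique. For $u\in C^1(\R^2)$, the derivative along characteristics is
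\[
Du:=\partial_xu+\phi\,\partial_zu.
\]

\begin{lemma}\label{l:char}
Let $w=(x,z)$ and $\eta\geq0$. Let $\gamma\in C^1(\R)$ satisfy $\gamma(x)=z$ and $|\gamma'(s)-\phi(s,\gamma(s))|\leq\eta$ for all $s$. Then
\[
|\gamma(x')-z-\phi(w)(x'-x)|\lesssim(\eta+|x'-x|)\,|x'-x|,\qquad x'\in\R.
\]
\end{lemma}

\begin{proof}
Let $t=|x'-x|$, and let $m$ be the maximum of $|\gamma'-\phi(w)|$ between $x$ and $x'$. The left hand side is at most $mt$. The Lipschitz condition gives $m\leq\eta+L\max\{t,\sqrt{mt}\}$, and therefore $m\leq2\eta+L^2t$.
\end{proof}

\begin{lemma}\label{l:bumps}
There is $A=A(L)\geq1$ such that for every $r>0$ there are points $w_j\in\R^2$ and smooth functions $\chi_j\colon\R^2\to[0,1]$, indexed by a countable set $\calN(r)$, with these properties:
\begin{itemize}
\item[(i)] $\chi_j$ is supported in $B(w_j,Ar)$, and every point lies in $\lesssim1$ of these balls;
\item[(ii)] for every $w$ there is $j$ with $\chi_j(w)=1$;
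\item[(iii)] $|\partial_z\chi_j|\lesssim r^{-2}$;
\item[(iv)] $|D\chi_j|\lesssim r^{-1}$ and $|D\chi_j(w)-D\chi_j(w')|\lesssim r^{-2}d(w,w')$.
\end{itemize}
A bounded set meets only finitely many of the balls in \textup{(i)}.
\end{lemma}

\begin{proof}
Let $\{w_j=(x_j,z_j)\}$ be a maximal $cr$-separated set, where $c=c(L)$ is so small that $d(w_j,w)\leq cr$ implies $\delta(w_j,w)\leq r$. Fix a smooth $\chi\colon\R^2\to[0,1]$ which equals $1$ on $[-1,1]^2$ and is supported in $[-2,2]^2$. Put $\chi_j=\chi(\xi,\zeta)$, where
\[
\xi=\frac{x-x_j}{r},\qquad\zeta=\frac{z-z_j-\phi(w_j)(x-x_j)}{r^2}.
\]
Everything except (iv) is immediate from $d\sim\delta$ and doubling. With $\upsilon=(\phi-\phi(w_j))/r$, we have
\[
D\chi_j=r^{-1}\big[\partial_1\chi(\xi,\zeta)+\upsilon\,\partial_2\chi(\xi,\zeta)\big].
\]
On $B(w_j,2Ar)$, the functions $\xi,\upsilon,\zeta$ are bounded, and Lipschitz for $d$ with constant $\lesssim1/r$. For $\zeta$, this follows from
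\[
r^2(\zeta(w')-\zeta(w))=[z'-z-\phi(w)(x'-x)]+(\phi(w)-\phi(w_j))(x'-x).
\]
This proves the first bound in (iv), and the second one when $d(w,w')\leq Ar$. For larger distances, the second bound follows from the first.
\end{proof}

\subsection{Two facts about embeddings}

Let $1\leq p<\infty$. If every finite subset of a separable metric space embeds into some $L^p$-space with distortion at most $D$, then the whole space embeds into $L^p[0,1]$ with distortion at most $D$. This is the usual ultraproduct argument, see \cite{O}. So it will always be enough to embed finite sets, with uniform bounds. We also recall a standard gluing argument.

\begin{lemma}\label{l:glue}
If $E_1,E_2\subset\He$ embed into $L^p$, then so does $E_1\cup E_2$.
\end{lemma}

\begin{proof}
A Banach space valued Lipschitz map on a subset of a doubling space extends to a Lipschitz map on the whole space \cite{LN1}. Let $F_1,F_2$ be such extensions of the two embeddings. The map $(F_1,F_2,\dist(\cdot,E_1))$ is Lipschitz, and only pairs $q\in E_1$, $q'\in E_2$ need a lower bound. Let $\eta>0$ be small. If $\dist(q',E_1)\geq\eta d(q,q')$, use the last coordinate. Otherwise choose $q''\in E_1$ with $d(q',q'')<\eta d(q,q')$. Then $\|F_1(q)-F_1(q')\|\geq(c(1-\eta)-C\eta)\,d(q,q')$, where $c,C>0$ depend only on $F_1$.
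\end{proof}

\section{Intrinsic Lipschitz graphs embed into $L^1$}\label{s:L1}

We begin with Theorem \ref{t:L1}, which has the shortest proof. We may assume that the graph is entire, and we use the notation of Section \ref{ss:bumps}. Fix a finite set $F\subset\R^2$. We will construct a random function $u\colon\R^2\to\R$ such that
\begin{equation}\label{e:goal}
\E|u(w)-u(w')|\sim d(w,w'),\qquad w,w'\in F,
\end{equation}
with constants depending only on $L$. Then $w\mapsto u(w)$ is the desired embedding of $F$ into $L^1$ of the probability space.

\subsection{The construction}

Choose scales $r_k=4^{-k}r_0$, $0\leq k\leq n$, so that for all distinct $w,w'\in F$ there is $k\in\{1,\dots,n\}$ with
\begin{equation}\label{e:scale}
2Ar_k<d(w,w')\leq8Ar_k.
\end{equation}
Apply Lemma \ref{l:bumps} at each scale, with disjoint index sets $\calN_k=\calN(r_k)$. Attach independent uniform signs $\sigma_j\in\{-1,1\}$ to all the indices. Let $\varepsilon>0$ be a small constant, depending only on $L$.

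Set $u_0(x,z):=x$, and write $M_k:=Du_k$, so that $M_0=1$. Once $u_{k-1}$ has been defined, put
\[
m_j:=\inf_{B(w_j,2Ar_k)}M_{k-1}\quad(j\in\calN_k),\qquad
u_k:=u_{k-1}+\varepsilon r_k\sum_{j\in\calN_k}\sigma_jm_j\chi_j.
\]
The number $m_j$ depends on finitely many signs, all from generations before $k$. Consequently $(u_k(w))_k$ and $(M_k(w))_k$ are martingales, and
\begin{equation}\label{e:means}
\E u_k(x,z)=x,\qquad\E M_k(w)=1.
\end{equation}
We will show that $u:=u_n$ satisfies \eqref{e:goal}. The main point is that the heights $m_j$ do not decay in expectation.

\begin{lemma}\label{l:positive}
If $\varepsilon$ is small enough, then $M_k\geq\frac12M_{k-1}>0$ everywhere for $1\leq k\leq n$, and $\frac12\leq\E m_j\leq1$ for every index $j$.
\end{lemma}

\begin{proof}
Assume that $M_{k-1}>0$. If $j\in\calN_k$ and $D\chi_j(w)\neq0$, then $0\leq m_j\leq M_{k-1}(w)$. By Lemma \ref{l:bumps}(i) and (iv),
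\[
|M_k(w)-M_{k-1}(w)|\leq C\varepsilon M_{k-1}(w).
\]
The first claim follows by induction.

Next, let $0\leq k<n$ and $d(w,w')\leq2Ar_{k+1}$. Let $1\leq i\leq k$, and let $j\in\calN_i$ be such that $D\chi_j$ is non-zero at $w$ or at $w'$. There are $\lesssim1$ such indices for each $i$. For each of them $w\in B(w_j,2Ar_i)$, so the first claim gives
\[
m_j\leq M_{i-1}(w)\leq2^{k-i+1}M_k(w).
\]
Using Lemma \ref{l:bumps}(iv) and $r_{k+1}/r_i=4^{-(k-i+1)}$, we obtain
\[
|M_k(w')-M_k(w)|\leq C\varepsilon\sum_{i=1}^k\frac{r_{k+1}}{r_i}\,2^{k-i+1}M_k(w)\leq\tfrac12M_k(w).
\]
Taking $w=w_j$ with $j\in\calN_{k+1}$ yields $\frac12M_k(w_j)\leq m_j\leq M_k(w_j)$. Now use \eqref{e:means}.
\end{proof}

\subsection{Proof of Theorem \ref{t:L1}}

Let $w=(x,z)$ and $w'=(x',z')$ be distinct points of $F$.

\emph{The upper bound.} Let $\gamma$ be a characteristic through $w$, and put $w'':=(x',\gamma(x'))$. The function $s\mapsto u(s,\gamma(s))$ has derivative $M_n>0$. So the sign of $u(w'')-u(w)$ is not random, and \eqref{e:means} gives
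\[
\E|u(w'')-u(w)|=|\E u(w'')-\E u(w)|=|x'-x|\leq d(w,w').
\]
The points $w'$ and $w''$ lie on the same vertical line. By Lemma \ref{l:char} with $\eta=0$, their height difference $h:=|z'-\gamma(x')|$ satisfies $h\lesssim d(w,w')^2$. Lemma \ref{l:bumps}(i), (iii) and the bound $\E m_j\leq1$ give
\begin{align*}
\E|u(w')-u(w'')|&\leq\sum_{k=1}^nr_k\sum_{j\in\calN_k}|\chi_j(w')-\chi_j(w'')|\\
&\lesssim\sum_{k=1}^n\min\{r_k,h/r_k\}\lesssim\sqrt h\lesssim d(w,w').
\end{align*}

\emph{The lower bound.} Choose $k$ as in \eqref{e:scale}, and $j\in\calN_k$ with $\chi_j(w)=1$. Then $\chi_j(w')=0$. Consider the martingale $Z_i:=u_i(w)-u_i(w')$. We can write
\[
Z_k-Z_{k-1}=\varepsilon r_km_j\sigma_j+Z',
\]
where neither $m_j$ nor $Z'$ depends on $\sigma_j$. Averaging first over $\sigma_j$, we find
\[
\E|Z_k-Z_{k-1}|\geq\varepsilon r_k\E m_j\geq\varepsilon r_k/2.
\]
Since $\E|Z_i|\leq\E|Z_n|$ for all $i$, it follows that $\E|Z_n|\geq\varepsilon r_k/4\gtrsim d(w,w')$. This proves \eqref{e:goal}, and the theorem. \qed

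\begin{remark}\label{r:higher}
An entire intrinsic Lipschitz graph of codimension one in $\He^n$ has a vertical tangent hyperplane at almost every point \cite{FSS3}. For $n\geq2$, this hyperplane contains a bi-Lipschitz copy of $\He$. If the graph embedded into $L^1$, then so would the finite subsets of the hyperplane, with uniformly bounded distortion. This contradicts \cite{CK2}.
\end{remark}

\section{An $\He$-regular surface which does not embed into Hilbert space}\label{s:example}

\subsection{Outline}

A function $\gamma\in C^2(\R)$ has the horizontal lift
\[
\widehat\gamma(x):=(x,\gamma'(x),\gamma(x))\in\He.
\]
For a family $\calG$ of such functions, let $K(\calG):=\{\widehat\gamma(x):\gamma\in\calG,\ 0\leq x\leq1\}$. We call $\calG$ \emph{coherent} if, for all $\gamma,\tilde\gamma\in\calG$ and $x\in\R$,
\[
\gamma(x)=\tilde\gamma(x)\quad\Longrightarrow\quad\gamma'(x)=\tilde\gamma'(x)\ \text{ and }\ \gamma''(x)=\tilde\gamma''(x).
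\]
The proof has two parts. First, a coherent family which is compact in $C^2$ lifts into an $\He$-regular surface. Second, such a family can contain many generations of diamonds.

The exponent $4$ comes from the following count. Changing the second derivative by about $a$ on an interval of length $\ell$ opens a diamond of height $a\ell^2$, and hence of width $\sqrt a\,\ell$ in the metric $d$. With random signs, about $a^{-2}$ generations fit under a fixed bound for the second derivative. Each generation contributes $(\sqrt a)^p$ to a uniform convexity inequality. The total $a^{p/2-2}$ is unbounded as $a\to0$ precisely when $p<4$.

\subsection{Coherent families lie on surfaces}

The next lemma rests on a local form of Glaeser's inequality for non-negative functions \cite{G}.

\begin{lemma}\label{l:surface}
Let $\calF$ be a coherent family of functions supported in $[0,1]$, and assume that $\calF$ is compact in $C^2(\R)$. Then $K(\calF)$ is contained in an $\He$-regular surface, and also in an entire intrinsic Lipschitz graph.
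\end{lemma}

\begin{proof}
The set $K:=K(\calF)$ is compact. By coherence, $g(\widehat\gamma(x)):=\gamma''(x)$ is well defined on $K$, and by compactness it is continuous. The second derivatives of the members of $\calF$ have a common bound, and a common modulus of continuity $\omega$. Compactness and coherence also imply that
\[
\omega_1(h):=\sup\big\{|\gamma''(x)-\tilde\gamma''(x)|:\gamma,\tilde\gamma\in\calF,\ x\in\R,\ |\gamma(x)-\tilde\gamma(x)|\leq h\big\}
\]
tends to zero with $h$.

Let $\gamma,\tilde\gamma\in\calF$ and $G:=|\gamma-\tilde\gamma|$. At a zero of $\gamma-\tilde\gamma$, its first two derivatives vanish. Hence $G\in C^2(\R)$, with $|G'|=|\gamma'-\tilde\gamma'|$ and $|G''|=|\gamma''-\tilde\gamma''|$. Fix $x'$ and put $h:=G(x')$. Taylor's formula, in the direction in which $G$ decreases, gives
\[
0\leq h-t|G'(x')|+\tfrac12t^2\big(\omega_1(h)+2\omega(t)\big),\qquad t>0.
\]
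If $h=0$, then $G'(x')=0$. Otherwise we take $t=T\sqrt h$ and get
\begin{equation}\label{e:glaeser}
|\gamma'(x')-\tilde\gamma'(x')|\leq\sqrt h\,\Big(\frac1T+\frac T2\big(\omega_1(h)+2\omega(T\sqrt h)\big)\Big),\qquad T>0.
\end{equation}
So the left hand side is always $O(\sqrt h)$, and it is $o(\sqrt h)$ uniformly as $h\to0$.

Now let $q=(x,y,z)=\widehat\gamma(x)$ and $q'=(x',y',z')=\widehat{\tilde\gamma}(x')$. With $h$ as above,
\begin{gather*}
h\leq|z'-z-y(x'-x)|+C|x'-x|^2,\\
|y'-y-g(q)(x'-x)|\leq|\tilde\gamma'(x')-\gamma'(x')|+\omega(|x'-x|)\,|x'-x|.
\end{gather*}
Together with \eqref{e:dist} and \eqref{e:glaeser}, these inequalities give \eqref{e:whitney}. If $F$ is the Whitney extension, then $\{F=0,\ YF>0\}$ is an $\He$-regular surface containing $K$. The same inequalities give
\[
|y'-y|\leq C\max\big\{|x'-x|,\ |z'-z-y(x'-x)|^{1/2}\big\}.
\]
Thus $K$ is an intrinsic Lipschitz graph, and it extends to an entire one.
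\end{proof}

\subsection{Coherent families with many diamonds}

Let $\mathbb B$ have modulus of convexity of power type $p\in[2,\infty)$. We use Pisier's inequality \cite{P}: every $\mathbb B$-valued martingale $V_0,\dots,V_N$ satisfies
\begin{equation}\label{e:pisier}
\sum_{k<N}\E\|V_{k+1}-V_k\|^p\leq C_{\mathbb B}\,\E\|V_N\|^p.
\end{equation}

\begin{proposition}\label{p:block}
There is an absolute constant $c_0>0$ with the following property. Let $0<\theta\leq1$ and $0<a\leq c_0\theta$. There is a finite coherent family $\calG$ of $C^2$ functions such that:
\begin{itemize}
\item[(i)] every $\gamma\in\calG$ vanishes outside $(0,1)$, has no zeros in $(0,1)$, and satisfies $|\gamma''|\leq2\theta$;
\item[(ii)] for every $\mathbb B$ and $p$ as above, the distortion $\Lambda$ of any embedding of $K(\calG)$ into $\mathbb B$ satisfies $\Lambda^p\geq c_{\mathbb B}\,\theta^2a^{p/2-2}$.
\end{itemize}
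\end{proposition}

\begin{proof}
We take $c_0\leq1/16$, and put $N:=\lfloor c_0\theta^2/a^2\rfloor$. Then $N\sim\theta^2/a^2$.

\emph{Step 1: intervals and bumps.} Let $b(s):=s^3(1-s)^3$ on $[0,1]$, and $b:=0$ elsewhere. Then $b\in C^2(\R)$, $0\leq b\leq1$, $|b''|\leq1$, and $b''$ is Lipschitz. For an interval $I$ with left endpoint $x_I$, put
\[
b_I(x):=|I|^2\,b\big((x-x_I)/|I|\big).
\]
Fix a large even integer $m$. The intervals of \emph{generation $k$} are the $m$-adic subintervals of $[0,1]$ of length $m^{-k}$. Let $t_i:=2(4/m^2)^{i/3}$. We choose the absolute constant $m$ so that
\[
\sum_{i\geq1}2(t_i+m^{-i})\leq\tfrac14.
\]
Call $I$ \emph{admissible} if, for every $i\geq1$, its ancestor $I'$ of length $m^i|I|$ (when it exists) satisfies $\dist(I,\partial I')\geq t_i|I'|$. The admissible intervals of each generation have total length at least $3/4$. If $I$ is admissible and $I'$ is as above, then
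\begin{equation}\label{e:dominate}
b_{I'}\geq|I'|^2t_i^3/8=4^i|I|^2\geq4^ib_I\quad\text{on }I.
\end{equation}

\emph{Step 2: the family.} Let $\sigma=(\sigma_I)$ be a choice of signs for the intervals of generations $0,\dots,N-1$. Put $\gamma_0:=0$. Given $\gamma_k$, call an interval $I$ of generation $k$ \emph{active} if it is admissible and $\sup_I|\gamma_k''|\leq\theta$. Define
\[
\gamma_{k+1}:=\gamma_k+a\sum_{I\text{ active, of generation }k}\sigma_Ib_I.
\]
Whether $I$ is active depends only on the signs of its active ancestors. Let $\gamma^\sigma:=\gamma_N$, and let $\calG$ consist of all the functions $\gamma^\sigma$.

By induction, $|\gamma_k''|\leq\theta+a\leq2\theta$. By \eqref{e:dominate}, the bumps of all the active proper descendants of an interval $I$ add up to at most $b_I/3$. The interval $[0,1]$ is active, so $|\gamma^\sigma|\geq\frac23ab>0$ in $(0,1)$. This proves (i).

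To check coherence, fix $\sigma,\tilde\sigma$ and $x$. Only the intervals containing $x$ in their interior contribute to the values of $\gamma^\sigma,\gamma^{\tilde\sigma}$ and their first two derivatives at $x$. Go through these intervals in decreasing order. They are active simultaneously for $\sigma$ and $\tilde\sigma$ until we reach an active $I$ with $\sigma_I\neq\tilde\sigma_I$. If this never happens, the two functions agree to second order at $x$. If it does, then
\[
|\gamma^\sigma(x)-\gamma^{\tilde\sigma}(x)|\geq2ab_I(x)-\tfrac23ab_I(x)>0.
\]
Hence $\calG$ is coherent.

\emph{Step 3: many intervals are active.} Choose the signs independently and uniformly at random. For fixed $x$, the sequence $\gamma_k''(x)$ is a martingale with increments at most $a$. Thus $\E|\gamma_k''(x)|^2\leq Na^2\leq\theta^2/16$. On an interval $I$ of generation $k$, the oscillation of $\gamma_k''$ is at most $Ca\sum_{i\geq1}m^{-i}$. This is at most $\theta/2$ if $c_0$ is small. By Chebyshev's inequality, an admissible interval is therefore active with probability at least $3/4$. It follows that
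\begin{equation}\label{e:active}
\sum_{I\text{ of generation }k}|I|\,\mathbb P(I\text{ is active})\geq\tfrac12,\qquad0\leq k<N.
\end{equation}

\emph{Step 4: the distortion.} Let $f\colon K(\calG)\to\mathbb B$ satisfy $d(q,q')\leq\|f(q)-f(q')\|\leq\Lambda d(q,q')$. Write $f^\sigma:=f\circ\widehat{\gamma^\sigma}$. The lifts have speed at most $\sqrt{1+4\theta^2}\leq3$, so $f^\sigma$ is $3\Lambda$-Lipschitz. On each interval $I=[s,t]$ of generation $k\leq N$, define
\[
V_k^\sigma:=\frac{f^\sigma(t)-f^\sigma(s)}{t-s}.
\]
For fixed $\sigma$, this is a martingale on $[0,1]$ with Lebesgue measure. By \eqref{e:pisier},
\begin{equation}\label{e:budget}
\sum_{k<N}\int_0^1\|V^\sigma_{k+1}-V^\sigma_k\|^p\,dx\leq C_{\mathbb B}(3\Lambda)^p.
\end{equation}

Let $I=[s,t]$ be active of generation $k$. Its midpoint $c$ is an endpoint of generation $k+1$, because $m$ is even. Hence
\[
e_I(\sigma):=f^\sigma(c)-\tfrac12f^\sigma(s)-\tfrac12f^\sigma(t)=\int_s^c(V_{k+1}^\sigma-V_k^\sigma)\,dx.
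\]
Let $\sigma^*$ be obtained from $\sigma$ by changing the sign $\sigma_I$. The interval $I$ remains active. The bumps of later generations vanish to second order at $s$, $c$ and $t$. So the lifted points over $s$ and $t$ do not change, while the $z$-coordinate of the point over $c$ changes by $2a|I|^2b(1/2)$. By \eqref{e:dist},
\[
\|e_I(\sigma)\|+\|e_I(\sigma^*)\|\geq\|f^\sigma(c)-f^{\sigma^*}(c)\|\gtrsim\sqrt a\,|I|.
\]
H\"older's inequality gives $\int_I\|V^\sigma_{k+1}-V^\sigma_k\|^p\geq|I|^{1-p}\|e_I(\sigma)\|^p$. Averaging over $\sigma$, we conclude that
\[
\E\int_I\|V^\sigma_{k+1}-V^\sigma_k\|^p\,dx\geq c_p\,a^{p/2}\,|I|\,\mathbb P(I\text{ is active}).
\]
Summing over $I$ and $k$, and using \eqref{e:active} and \eqref{e:budget}, we obtain $\Lambda^p\geq c_{\mathbb B}Na^{p/2}$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{t:example}}

For all large $n$, let $\calG_n$ be the family from Proposition \ref{p:block} with $\theta=1/n$ and $a=2^{-n}$. Move it to the interval $[2^{-n},2^{-n+1}]$ by setting
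\[
\calF_n:=\{x\mapsto4^{-n}\gamma(2^nx-1):\gamma\in\calG_n\},\qquad\calF:=\{0\}\cup\bigcup_n\calF_n.
\]
Each $\calF_n$ is finite, and its members tend to $0$ in $C^2$ as $n\to\infty$. So $\calF$ is compact. It is coherent, because each $\calF_n$ is coherent, the intervals have disjoint interiors, and a member of $\calF_n$ has no zeros inside its interval. By Lemma \ref{l:surface}, the set $K(\calF)$ lies in an $\He$-regular surface $S$, and in an entire intrinsic Lipschitz graph.

The part of $K(\calF_n)$ over $[2^{-n},2^{-n+1}]$ is the image of $K(\calG_n)$ under a dilation and a left translation. These parts converge to the origin $o$. Hence every neighbourhood of $o$, in the surface or in the graph, contains similar copies of $K(\calG_n)$ for all large $n$. If it embedded into $\mathbb B$ with distortion $\Lambda$, we would have
\[
\Lambda^p\geq c_{\mathbb B}\,n^{-2}\,2^{n(2-p/2)}
\]
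for all large $n$. This is impossible for $p<4$. \qed

\section{Big pieces which embed into $L^p$}\label{s:pieces}

We return to an entire intrinsic $L$-Lipschitz function $\phi$ with graph $\Gamma$, and to the notation of Section \ref{ss:bumps}. The plan is to find, at each scale, a separating function whose horizontal derivative is small wherever $\Gamma$ is flat at that scale.

\subsection{Flatness and smooth approximation}

A \emph{vertical plane} is a set $P=\{n_1x+n_2y=c\}$ with $n_1^2+n_2^2=1$. The distance from $(x,y,z)$ to $P$ is $|n_1x+n_2y-c|$. The integral version of the vertical $\beta$-numbers of \cite{CFO} is
\[
\beta(q,r):=\inf_P\ r^{-4}\int_{\Gamma\cap B(q,r)}\dist(\cdot,P)\,d\calH^3,
\]
where the infimum is over vertical planes. The strong geometric lemma \cite{CLY} states that
\begin{equation}\label{e:SGL}
\int_0^R\int_{\Gamma\cap B(q_0,R)}\beta(q,r)^4\,d\calH^3(q)\,\frac{dr}r\lesssim R^3,\qquad q_0\in\Gamma,\ R>0.
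\end{equation}
It is convenient to work with the parametric numbers
\[
\alpha(w,r):=\min_T\ r^{-4}\int_{B(w,r)}|\phi(x',z')-T(x')|\,dx'dz',
\]
where $T$ runs over the affine functions of one variable. Let $T_{w,r}$ be a minimiser. Testing with the constant $\phi(w)$ gives $\alpha\lesssim1$. Since $B(w,r)$ contains a parallelogram $\{\delta(w,\cdot)\leq cr\}$, every affine $T$ satisfies
\begin{equation}\label{e:affine}
\sup_{|x'-x|\leq r}|T(x')|\lesssim r^{-3}\int_{B(w,r)}|T|,\qquad w=(x,z).
\end{equation}

\begin{lemma}\label{l:alphabeta}
If $q\in\Gamma$ corresponds to $w$, then $\alpha(w,r)\lesssim\beta(q,r)$.
\end{lemma}

\begin{proof}
Let $P=\{n_1x+n_2y=c\}$, and let $\eta>0$ be small depending on $L$. If $|n_2|\geq\eta$, we use $T(x')=(c-n_1x')/n_2$. If $|n_2|<\eta$, then on $B(w,r)$ the function $n_1x'+n_2\phi-c$ differs by at most $\eta r$ from an affine function of slope $n_1$, and $|n_1|\geq1/2$. By \eqref{e:affine}, its absolute value has integral $\gtrsim r^4\gtrsim r^4\alpha(w,r)$.
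\end{proof}

We record three consequences of \eqref{e:affine}. First, $|T_{w,r}-\phi(w)|\lesssim r$ on $[x-r,x+r]$. In particular $T_{w,r}$ has slope $\lesssim1$, and $T_{w,r}(x)\to\phi(w)$ as $r\to0$. Second, if $B(w',r')\subset B(w,r)$ and $r'\sim r$, then
\begin{equation}\label{e:compare}
|T_{w,r}-T_{w',r'}|\lesssim r\alpha(w,r)\quad\text{on }[x-r,x+r].
\end{equation}
Third, summing \eqref{e:compare} over the radii $2^{-i}r$ gives
\begin{equation}\label{e:telescope}
|\phi(w)-T_{w,r}(x)|\lesssim r\alpha^*(w,r),\qquad\alpha^*(w,r):=\sum_{i\geq0}2^{-i}\alpha(w,2^{-i}r).
\end{equation}

For $r>0$, take the bumps of Lemma \ref{l:bumps}, put $\psi_j:=\chi_j/\sum_i\chi_i$, and define the smooth function
\[
\phi_r(x,z):=\sum_{j\in\calN(r)}\psi_j(x,z)\,T_{w_j,Ar}(x).
\]
Let $C_1=C_1(L)$ be a large constant, and let $\kappa$ be a power of two with $\kappa\geq C_1+2A$. We have $\sum\psi_j=1$ and $|\partial_z\psi_j|\lesssim r^{-2}$. Therefore \eqref{e:compare} gives, for $w'=(x',z')\in B(w,C_1r)$,
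\begin{equation}\label{e:smooth}
|\phi_r(w')-T_{w,\kappa r}(x')|\lesssim r\alpha(w,\kappa r),\qquad|\partial_z\phi_r(w')|\lesssim r^{-1}\alpha(w,\kappa r).
\end{equation}
In particular, $|\phi_r-\phi|\lesssim r$ everywhere.

\subsection{An auxiliary planar metric}

Put $\lambda_r(x,z):=\sup_{|h|\leq r^2}|\partial_z\phi_r(x,z+h)|$. Define the \emph{$r$-length} of a polygonal path in $\R^2$ as
\[
\int\lambda_r\,|dx|+r^{-2}\,|dz-\phi_r\,dx|,
\]
and let $d_r(w,w')$ be the infimum of the $r$-lengths of the polygonal paths from $w$ to $w'$.

\begin{lemma}\label{l:dr}
There is $\eta=\eta(L)\in(0,1)$ such that the following holds for $w=(x,z)$ and $w'=(x',z')$.
\begin{itemize}
\item[(i)] If $t:=d(w,w')\leq r$, then $r\,d_r(w,w')\lesssim t\,\alpha^*(w,\kappa r)+t^2/r$.
\item[(ii)] If $|x'-x|\leq\eta r$ and $|z'-z-\phi(w)(x'-x)|\geq2r^2$, then $d_r(w,w')\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
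For (i), follow the line of slope $\phi(w)$ from $w$ until the first coordinate is $x'$, and then move vertically to $w'$. The vertical part has Euclidean length $\lesssim t^2$. If $C_1$ is large, this path and its vertical translates by at most $r^2$ lie in $B(w,C_1r)$. On the first part, \eqref{e:telescope}, \eqref{e:smooth} and the bound on the slope of $T_{w,\kappa r}$ give
\[
\lambda_r\lesssim r^{-1}\alpha(w,\kappa r),\qquad|\phi(w)-\phi_r|\lesssim r\alpha^*(w,\kappa r)+t.
\]
Integrating these bounds proves (i).

For (ii), let $\gamma\colon\R\to\R$ solve $\gamma'(s)=\phi_r(s,\gamma(s))$ with $\gamma(x)=z$. By Lemma \ref{l:char}, $|z'-\gamma(x')|\geq2r^2-C\eta r^2\geq r^2$ if $\eta$ is small. Put $G(s,v):=v-\gamma(s)$. At points where $|G|\leq r^2$,
\[
|dG|\leq|dv-\phi_r\,ds|+|\phi_r(s,v)-\phi_r(s,\gamma(s))|\,|ds|\leq|dv-\phi_r\,ds|+r^2\lambda_r|ds|.
\]
Along a path from $w$ to $w'$, the function $|G|$ must pass from $0$ to $r^2$. So the $r$-length of the path is at least $1$.
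\end{proof}

We use the following consequence of the Klein--Plotkin--Rao decomposition \cite{KPR}, due to Rao \cite{R}.

\begin{thm}\label{t:rao}
There is an absolute constant $c>0$ with the following property. Let $\rho$ be the path metric of a finite connected planar graph with positive edge lengths. There is a random function $g$ from the vertices to $[0,1]$ which is $1$-Lipschitz for every outcome, and satisfies $\E|g(v)-g(v')|\geq c$ whenever $\rho(v,v')\geq1$.
\end{thm}

\begin{proposition}\label{p:Lp}
There is $C_0=C_0(L)\geq1$ such that the following holds. Let $1\leq p<\infty$ and $E\subset B(w_0,R)$. Assume that
\[
\sum_{r\in2^{\mathbb Z},\ r\leq C_0R}\alpha(w,r)^p\leq\Lambda^p,\qquad w\in E.
\]
Then $E$ embeds into $L^p$ with distortion $\lesssim1+\Lambda$.
\end{proposition}

\begin{proof}
Let $F\subset E$ be finite, and let $t_0$ be the least distance between distinct points of $F$. Fix a dyadic $r\leq C_0R/\kappa$. Join each pair of points of $F$ by a polygonal path whose $r$-length is almost minimal. After subdivision at the intersections, these paths form a finite plane graph. Give each edge its $r$-length, plus a very small positive amount. We can arrange that the path metric $\rho_r$ satisfies
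\[
d_r\leq\rho_r\leq d_r+(t_0/r)^2\quad\text{on }F.
\]
Let $g_r$ be the random function from Theorem \ref{t:rao}, regarded as a map from $F$ into $L^p$ of its probability space. Define
\[
f(w):=\big(x,\ (r\,g_r(w))_r\big),\qquad w=(x,z)\in F,
\]
with values in the $\ell^p$-sum of $\R$ and these spaces. The target is an $L^p$-space.

Let $w,w'\in F$ be distinct, and put $t=d(w,w')$. For $r<t$, we use $r|g_r(w)-g_r(w')|\leq r$. For $r\geq t$, Lemma \ref{l:dr}(i) and $t_0\leq t$ give
\[
r|g_r(w)-g_r(w')|\lesssim t\,\alpha^*(w,\kappa r)+t^2/r.
\]
By Minkowski's inequality, the sequence $(\alpha^*(w,\kappa r))_r$ has $\ell^p$-norm at most $2\Lambda$. The other terms form geometric series. Hence $\|f(w)-f(w')\|\lesssim(1+\Lambda)t$.

For the lower bound, put $H:=|z'-z-\phi(w)(x'-x)|$. If $H=0$, then $|x'-x|\sim t$. Otherwise choose a dyadic $r$ with $2r^2\leq H<8r^2$. Since $H\lesssim R^2$, this scale is among those used if $C_0$ is large. If $|x'-x|>\eta r$, then again $|x'-x|\sim t$, and the first coordinate of $f$ suffices. If $|x'-x|\leq\eta r$, then $r\sim t$, and Lemma \ref{l:dr}(ii) gives $\rho_r(w,w')\geq1$. Therefore
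\[
\|f(w)-f(w')\|\geq r\,\E|g_r(w)-g_r(w')|\gtrsim t.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{t:pieces} and Corollary \ref{c:regular}}

\begin{proof}[Proof of Theorem \ref{t:pieces}]
Identify $\Gamma\cap B$ with $B(w_0,R)$, and put
\[
\Sigma(w):=\sum_{r\in2^{\mathbb Z},\ r\leq C_0R}\alpha(w,r)^4.
\]
We have $\alpha(w,r)\lesssim\alpha(w,s)$ for $r\leq s\leq2r$. So Lemma \ref{l:alphabeta} and \eqref{e:SGL} give $\int_{B(w_0,R)}\Sigma\,d\calH^3\lesssim R^3$. For a suitable $C=C(L)$, the set $E:=\{w\in B(w_0,R):\Sigma(w)\leq C/\varepsilon\}$ therefore omits measure at most $\varepsilon R^3$. For $p\geq4$, the $\ell^p$-norm is bounded by the $\ell^4$-norm. Thus Proposition \ref{p:Lp} applies with $\Lambda=(C/\varepsilon)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:regular}]
By compactness and Lemma \ref{l:glue}, it is enough to embed a neighbourhood of each point of the surface. Near such a point, the surface agrees with an entire intrinsic Lipschitz graph $\Gamma$. The first statement now follows from Theorem \ref{t:L1}.

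For the second statement, let $F$ be a local defining function whose horizontal gradient is H\"older continuous with exponent $s>0$. Integrating along a geodesic between nearby points $q,q'$ of the surface gives
\[
|XF(q)(x'-x)+YF(q)(y'-y)|\lesssim d(q,q')^{1+s}.
\]
The horizontal gradient is locally bounded away from zero. Hence $\beta(q,r)\lesssim r^s$ for all small $r$, uniformly for $q$ in a smaller neighbourhood. By Lemma \ref{l:alphabeta}, Proposition \ref{p:Lp} applies there with $p=2$.
\end{proof}

\end{document}
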